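# Integrable systems on the two-sphere with a first integral of any prescribed degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a smooth natural Hamiltonian system on $S^2$, with nonconstant potential, whose lowest nontrivial polynomial integral has degree exactly $n$. The case $n=5$ solves a problem of Bolsinov, Matveev, Miranda and Tabachnikov. We also construct real-analytic geodesic flows on $S^2$ with this property for every $n\ge3$. Finally, we extend Valent's explicit systems with a cubic integral to arbitrary cubic surfaces, which removes the rotational symmetry of the metric.

## 1. Introduction

A natural Hamiltonian on a surface is $H=K+V$, where $K=|p|_g^2$ for a Riemannian metric $g$ and $V$ is a function on the surface. Singularities are not allowed. An *integral* is a function, polynomial in the momenta, that Poisson commutes with $H$.

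We say that $H$ has **exact degree $n$** if it has an integral $Q$ of degree $n$ whose leading part is functionally independent of $K$, and every integral is a polynomial in $H$ and $Q$. Such a system is Liouville integrable, and its integrals of degree less than $n$ are polynomials in $H$.

### Known results

Valent [V1] classified the systems with a metric of revolution, a potential $f(\theta)\cos\phi+g(\theta)$, and a cubic integral of a prescribed form. They are

$$H=\frac1{2\lambda}\Big(Fp_\zeta^2+\frac{F'^2-2FF''}{4F}\,p_\phi^2\Big)+\frac{c_1\sqrt F\cos\phi+c_2\zeta+c_3}{\lambda},\qquad \lambda=1\ \text{ or }\ \lambda=\zeta, \tag{1}$$

where $F(\zeta)$ is a polynomial of degree at most 3. He also determined on which manifolds they are defined. The family contains the systems of Goryachev–Chaplygin, Selivanova and Dullin–Matveev. Its local form had been found earlier by Yehia [Y1]. For quartic analogues see [Y2, V2].

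In higher degree, the best results I know on $S^2$ concern geodesic flows.

* Kiyohara [K2] constructed Zoll metrics with an integral of any degree $n\ge3$. Matveev [M] proved that they have no nontrivial integral of lower degree. These metrics are smooth but not analytic.
* There are superintegrable metrics of revolution with an additional cubic integral [MS, DMPS], or with one of any odd degree [V3]. All of them have a linear integral.

Problem 3.5 of [BMMT] asks: *Construct a natural Hamiltonian system with a nonconstant potential on $S^2$ that admits a nontrivial polynomial integral of degree 5 and does not admit any nontrivial integrals of smaller degrees.* I know of no previous solution in any degree $n\ge5$. Nor do I know of a real-analytic metric on $S^2$ whose lowest nontrivial integral has degree $n\geq5$.

### New results

**Theorem 1.** *For every $n\ge3$ there is a $C^\infty$ natural Hamiltonian on $S^2$, with nonconstant potential, of exact degree $n$. The potential depends on an arbitrary function of one variable. The same holds on $\mathbb{RP}^2$, and on $\mathbb R^2$ with a complete metric.*

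**Theorem 2.** *Let $g_0$ be a real-analytic metric of revolution on $S^2$ with at least one non-closed geodesic, for example a non-round ellipsoid of revolution. For every $n\ge3$, the metric $g_0$ is a $C^\infty$-limit of real-analytic metrics whose geodesic flows have exact degree $n$.*

For the third result, let $\Phi$ be a real polynomial of degree at most 3 on $\mathbb R^3$, with cubic part $\Phi_3$. Let $\Sigma$ be the regular part of $\{\Phi=0\}$. For $p\in T_x^*\Sigma$ put $v=\nabla\Phi(x)\times p$, which does not depend on the extension of $p$ to $\mathbb R^3$. Let $\lambda_0,\lambda_1$ be affine functions on $\mathbb R^3$ with linear parts $\lambda_0',\lambda_1'$.

**Theorem 3.** *Where $\lambda_0\ne0$, the functions*

$$H=\frac{\tfrac12\Phi''_x(v,v)+\lambda_1(x)}{\lambda_0(x)},\qquad Q=\Phi_3(v)+\lambda_1'(v)-H\,\lambda_0'(v)$$

*Poisson commute on $T^*\Sigma$. Moreover:*

*(a) The systems (1) arise from $\Phi=x_1^2+x_2^2-F(x_3)$.*

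*(b) Every compact component of $\Sigma$ is a sphere. If $\lambda_0$ does not vanish on it, then $H$ or $-H$ is a real-analytic natural Hamiltonian there.*

*(c) For a nonempty open set of pairs $(\Phi,\lambda_0)$ and all $\lambda_1$, this gives a system on $S^2$ whose metric has no Killing vector field and whose lowest nontrivial integral is the cubic $Q$.*

The systems of Theorem 1 are not analytic: the potential vanishes on a disc, and the system is rotationally symmetric outside that disc. I do not settle whether *analytic* examples with nonconstant potential exist for $n\ge5$.

### Method

We use an integral with a linear factor of high multiplicity, an idea of Kiyohara [K2]. Its fibrewise critical values are Riemann invariants, as in Bialy–Mironov [BM]. In our setting there are three of them for every $n$, one real and two complex conjugate. This reduces the problem to one nonlinear $\bar\partial$-equation.

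For Theorem 1 we arrange that a circle at finite Riemannian distance lies at infinite distance for this equation. The deformation then vanishes to infinite order along the circle, and a potential can be added beyond it.

## 2. Reduction to one complex equation

Fix $n\ge3$ and put $\kappa=n-2$. In coordinates $(r,\phi)$ with momenta $(P,L)$, consider

$$K=P^2+BL^2,\qquad Q=L^\kappa\,(K+bPL+eL^2), \tag{2}$$

where $B>0$, $b$ and $e$ are functions of $(r,\phi)$.

Put $t=P/L$, $\Delta=t^2+B$ and $E=\Delta+bt+e$. On the complex conic $K=1$ we have $L^2=1/\Delta$ and $Q^2=E^2/\Delta^n$. The critical points of $Q$ on this conic with $Q\neq0$ are therefore given by

$$ntE-(2t+b)\Delta=\kappa t^3+(n-1)bt^2+(\kappa B+ne)t-bB=0. \tag{3}$$

In our applications, (3) has a real root $t_0$, at which $E/\Delta>0$, and non-real roots $t_1$ and $t_2=\bar t_1$, with $b/t_1$ small. Using principal branches, define

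$$w_0=\Delta\,(E/\Delta)^{-2/\kappa}\big|_{t=t_0},\qquad w_j=(t_j^2+B)\Big(1+\frac b{2t_j}\Big)^{-2/\kappa}\quad(j=1,2).$$

If $w_1\ne0$, equation (3) shows that the three critical values of $Q^2$ are

$$w_0^{-\kappa},\qquad (2/n)^2w_1^{-\kappa},\qquad (2/n)^2w_2^{-\kappa}. \tag{4}$$

For $k>0$, the scaling $(B,b,e)\mapsto(k^2B,kb,k^2e)$ multiplies each $t_j$ by $k$ and each $w_j$ by $k^2$.

**Lemma 1.** *Let $r=r(y,\phi)$ with $r_y>0$, and take derivatives in the coordinates $(y,\phi)$. Suppose that $w_0$ depends only on $y$ and that $w_1\,\partial_yw_0\neq0$ on a dense set. Then $\{K,Q\}=0$ if and only if*

$$Br_\phi=t_0,\qquad Dw_1=i(1-M)\,\partial_\phi w_1,\qquad\text{where}\quad D=\partial_y+i\partial_\phi,\quad M=\frac{iBr_y}{t_0-t_1}. \tag{5}$$

*Proof.* The bracket $\{K,L\}$ is divisible by $L^2$, so $\{Q,K\}$ is $L^{\kappa+1}$ times a quadratic form in $(P,L)$. It therefore vanishes identically if and only if it vanishes for $t=t_0,t_1,t_2$.

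At the corresponding critical points, $d_pQ=\Lambda\,d_pK$ for some $\Lambda$. The critical value $q_j$ satisfies $dq_j=d_xQ-\Lambda\,d_xK$. Hence at those points

$$\{Q,K\}=K_p\cdot dq_j=2L\Big(\frac{t_j-Br_\phi}{r_y}\,\partial_y+B\,\partial_\phi\Big)q_j .$$

By (4), in the equations $\{Q,K\}=0$ we may replace $q_j$ by $w_j$. The equation for $j=0$ is $Br_\phi=t_0$. Given this, the equation for $j=1$ is the second equation of (5), and the one for $j=2$ is its conjugate. ∎

Next we recover $(B,b,e)$ from $(w_0,w_1,w_2)$, with control as the three roots collide.

**Lemma 2.** *There are a neighbourhood $\mathcal U\subset\mathbb C$ of $[0,1]$ and bounded holomorphic functions $\hat B,\hat b,\hat e,\tau_0,\tau_1,\tau_2$ of $(\nu,\xi,\xi')$, for $\nu\in\mathcal U$ and $(\xi,\xi')$ in a fixed bidisc about $0$, with the following properties.*

1. *At $\xi=\xi'=0$ they equal $1,\ 0,\ -\frac\kappa n(1-\nu^2),\ 0,\ -i,\ i$ respectively.*
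2. *For $\nu\ne0$, the roots of (3) for $(\hat B,\hat b,\hat e)$ are $\nu\tau_j$. The invariant $w_0$ depends only on $\nu$, and*
$$w_1=1-\nu^2+\nu^{10}\xi,\qquad w_2=1-\nu^2+\nu^{10}\xi'.$$
*For $\nu=1$, this is the only triple near $(1,0,0)$ with these invariants.*
3. *Exchanging $\xi$ and $\xi'$ fixes $\hat B,\hat e$ and sends $(\hat b,\tau_0,\tau_1,\tau_2)$ to $-(\hat b,\tau_0,\tau_2,\tau_1)$. If $\nu$ is real and $\xi'=\bar\xi$, then $\hat B,\hat b,\hat e,\tau_0$ are real and $\tau_2=\bar\tau_1$.*

*Proof.* Write $(B,b,e)=\big(1,0,-\frac\kappa n(1-\nu^2)\big)+\nu^3h$ with $h\in\mathbb C^3$, and put $t=\nu\tau$. After division by $\nu^3$, equation (3) becomes

$$\kappa\tau^3+(n-1)\nu^2h_2\tau^2+\big(\kappa+\nu(\kappa h_1+nh_3)\big)\tau-h_2(1+\nu^3h_1)=0 .$$

At $h=0$ the roots $0,-i,i$ are simple. So the $\tau_j$ and $w_j$ are holomorphic in $(\nu,h)$ near $[0,1]\times\{0\}$.

At $h=0$, the differentials with respect to $(B,b,e)$ are

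$$d\log w_0=\frac n\kappa\,\frac{\kappa\nu^2\,dB-2\,de}{2+\kappa\nu^2},\qquad dw_{1,2}=-\frac n\kappa\,(de\mp i\nu\,db). \tag{6}$$

Let $J(\nu)$ be the corresponding Jacobian matrix of $(w_0,w_1,w_2)$. By (6), $\nu^2J^{-1}$ is holomorphic near $[0,1]$.

Put $h=\nu^5x$. The increment of $(w_0,w_1,w_2)$ is then $\nu^8Jx+\nu^{10}\mathcal R(\nu,x)$, with $\mathcal R$ holomorphic and $O(|x|^2)$. Property 2 amounts to

$$x=\nu^2J^{-1}\big((0,\xi,\xi')-\mathcal R(\nu,x)\big).$$

The implicit function theorem gives a unique small solution, uniformly for $\nu$ near $[0,1]$. Property 3 follows from uniqueness, since (3) is preserved by $(b,t)\mapsto(-b,-t)$ and by complex conjugation. ∎

Put
$$T=\tau_0/\hat B,\qquad S=i\hat B/(\tau_0-\tau_1).$$
At $\xi=\xi'=0$ we have $T=0$ and $S=1$.

### The background metrics

Write $s=e^y$ and $z=se^{i\phi}$, so that $\partial_y=s\partial_s$ and $D=2\bar z\,\partial_{\bar z}$. Given a positive function $a(s)$, define

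$$B_0=1+\frac1a,\quad \nu=\frac1{\sqrt{1+a}},\quad \mu=a(1+a)^4,\quad \sigma=\frac{\sqrt a}{1+a},\quad \chi=\frac{\sigma_y}\sigma,\quad r_0=\int_{-\infty}^y\sigma\,dy .$$

These satisfy

$$B_0(1-\nu^2)=1,\qquad B_0\nu^{10}\mu=1,\qquad B_0\sigma=\nu\sqrt{B_0}. \tag{7}$$

The background metric is $dr_0^2+d\phi^2/B_0$. We use two choices of $a$.

**Case I.** Take $a=\ell(1+\ell)^3$, where $\ell=\log(1+s^2)$.

**Case II.** Let $g_0=dr_0^2+\rho(r_0)^2d\phi^2$, $0<r_0<r_*$, be a real-analytic metric on $S^2$, rescaled so that $\rho<1$. Take
$$a=\frac{\rho^2}{1-\rho^2},\qquad dy=\frac{dr_0}{\rho\sqrt{1-\rho^2}},$$
normalised by $s/r_0\to1$ as $r_0\to0$. At each pole, $\rho$ is an odd analytic function of the distance to the pole, with derivative $1$. Hence $a$ extends to an even analytic function on $\mathbb R\cup\{\infty\}$, with $a\sim(c_\infty s)^{-2}$ at infinity for some $c_\infty>0$.

In both cases, $a$ is even and analytic at $0$, and $a=s^2+O(s^4)$.

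### The equation

Call a function $u(s,\phi)$ *symmetric* if $u(s,-\phi)=\overline{u(s,\phi)}$ for real $s,\phi$. Let $\partial_\phi^{-1}$ divide the $m$-th Fourier mode by $im$ for $m\ne0$, and annihilate the zero mode.

Let $u$ be symmetric, with $\mu u$ small. Evaluate the functions of Lemma 2 at
$$\nu=\nu(s),\qquad \xi=\mu\,u(s,\phi),\qquad \xi'=\mu\,u(s,-\phi),$$
and set

$$B=B_0\hat B,\qquad b=\sqrt{B_0}\,\hat b,\qquad e=B_0\hat e,\qquad r=r_0+\sigma\,\partial_\phi^{-1}T. \tag{8}$$

By Lemma 2, these four functions are real, $T$ is real and odd in $\phi$, and $S$ is symmetric. By scaling and (7), we have $t_j=B_0\sigma\tau_j$ and

$$w_0=B_0\Big(1-\frac{\kappa}{nB_0}\Big)^{-2/\kappa},\qquad w_1=1+u,\qquad Br_\phi=t_0 .$$

Thus (5) reduces to the single equation

$$Du=\mathcal N(u):=i(1-M)u_\phi,\qquad M=S\,\frac{r_y}{\sigma}=S\,\big(1+\partial_\phi^{-1}(T_y+\chi T)\big). \tag{9}$$

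The function $\mathcal N(u)$ is again symmetric. The solution $u=0$ gives the background metric, with $Q=L^\kappa(K-\frac\kappa nL^2)$. We shall find a solution close to $\varepsilon/z$.

## 3. Regularity at the poles

Let $\mathcal O=\mathbb C\{z,\bar z\}$ and $\mathcal O_\infty=\mathbb C\{1/z,1/\bar z\}$ be the rings of convergent power series. We prescribe the singular part of $u$ at $z=0$ by means of an exact local solution, whose data are marked by $\flat$.

Let $\varepsilon>0$ and $c=-\kappa\varepsilon/n$. On the Euclidean plane, with coordinate $Z=X_1+iX_2=re^{i\phi}$ and Cartesian momenta $p_1,p_2$, the function $L^\kappa(K+cLp_2)$ is an integral. It has the form (2), with

$$(r^2B,\ rb,\ r^2e)=(1,\ cX_2,\ cX_1). \tag{10}$$

By scaling, $r^2w_0$ is an analytic function of $(cZ,c\bar Z)$ equal to $1$ at the origin. So $s=w_0^{-1/2}$ defines an analytic local coordinate $z=se^{i\phi}$.

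For $B=1$ and small $b,e$, the function $w_1$ vanishes when $e=ib$, because then $t_1=-i$. By (6), it equals $-\frac n\kappa(e-ib)$ times a unit with value $1$ at the origin. Hence the invariant $w_1$ of the flat model is

$$w^\flat=\frac\varepsilon z\,\Upsilon(\varepsilon z,\varepsilon\bar z),\qquad \Upsilon(0,0)=1,$$

where $\Upsilon$ is a convergent series independent of $\varepsilon$. Its coefficients are real, because $\phi\mapsto-\phi$ changes the sign of $b$ and so conjugates $w_1$.

By Lemma 1, the flat model satisfies (5). Since $Dw^\flat\in\bar zz^{-1}\mathcal O$ and $zw^\flat_\phi$ is a unit of $\mathcal O$, we obtain

$$1-M^\flat\in\bar z\,\mathcal O. \tag{11}$$

**Lemma 3.** *Let $u$ be symmetric.*

*(a) If $u-w^\flat\in\mathcal O$, then $\mathcal N(u)-Dw^\flat\in\bar z\mathcal O$. Moreover, the metric and the function $Q$ defined by (2) and (8) extend analytically to $z=0$.*

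*(b) In Case II, if $u\in\mathcal O_\infty$, then $\mathcal N(u)\in s^{-2}\mathcal O_\infty$, and the metric and $Q$ extend analytically to $z=\infty$.*

*Proof.* (a) Write $\equiv$ for congruence modulo the ideal $s^2\mathcal O=z\bar z\,\mathcal O$. The operators $\partial_y$ and $\partial_\phi^{-1}$ preserve $\mathcal O$ and this ideal.

Put $\xi^\flat=s^2w^\flat\in\bar z\mathcal O$. By scaling and the uniqueness in Lemma 2,
$$(s^2B^\flat,\ sb^\flat,\ s^2e^\flat)=(\hat B,\hat b,\hat e)\big(1,\xi^\flat,\overline{\xi^\flat}\big).$$
The first equation of (5) gives $r^\flat_\phi=sT^\flat$. The function $r^\flat/s$ lies in $\mathcal O$ and equals $1$ at the origin, so its mean over $\phi$ is $\equiv1$. Therefore
$$r^\flat/s\equiv1+\partial_\phi^{-1}T^\flat,\qquad M^\flat=S^\flat\,r^\flat_y/s .$$

For the background, the functions $\nu$, $\chi$, $s^2B_0$, $\sigma/s$, $r_0/s$ and $\mu/s^2$ are all $\equiv1$. The hypothesis on $u$ gives $\xi\equiv\xi^\flat$. Comparing with (8) and (9), we see that
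$$s^2B,\quad sb,\quad s^2e,\quad r/s,\quad M$$
lie in $\mathcal O$ and are congruent to their flat counterparts. By this and (11),

$$\mathcal N(u)-Dw^\flat=i(M^\flat-M)\,u_\phi+i(1-M^\flat)\,(u-w^\flat)_\phi\ \in\ \bar z\mathcal O .$$

Now $Z=re^{i\phi}=z\,(r/s)$ is an analytic coordinate, and $r^2$ generates the ideal $s^2\mathcal O$. The congruences show that (10) holds modulo $r^2$. So there are real-analytic functions $B_1,b_1,e_1$ such that

$$K=p_1^2+p_2^2+B_1L^2,\qquad Q=L^\kappa\big(K+cLp_2+b_1(X_1p_1+X_2p_2)L+e_1L^2\big),$$

where $L=X_1p_2-X_2p_1$. This proves (a).

(b) The substitution $z\mapsto1/(c_\infty z)$, $r\mapsto r_*-r$ reverses the signs of $dy$, $d\phi$, $P$ and $L$. It preserves the form of (8), of $M$ and of $K$, and that of $Q$ up to sign. In the new coordinate $\xi\equiv0$, so the congruences above hold with $c=0$, $r^\flat=s$ and $M^\flat=1$. Both assertions follow. ∎

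## 4. Solving the equation

For small $\alpha>0$ let
$$\Omega_\alpha=\{s\in\mathbb C:\ |\operatorname{Im}s|<\alpha(1+|\operatorname{Re}s|)\}.$$
In Case I put $\Omega=\Omega_\alpha$. In Case II put $\Omega=\Omega_\alpha\cup\Omega_\alpha^{-1}$, an annular neighbourhood of $\mathbb R\cup\{\infty\}$ in the Riemann sphere.

Fix $\alpha$ so small that the following hold.

* The functions $\nu,\chi,\mu$ are holomorphic on $\Omega$, and $\nu(\Omega)$ is relatively compact in $\mathcal U$.
* The functions $\nu_y$ and $\chi$ are bounded on $\Omega$, and
$$|\mu|+|\mu_y|\le C\min\big(|s|^2,|s|^{1/4}\big). \tag{12}$$

In Case II this is possible by compactness. In Case I it holds because on $\Omega_\alpha$ the function $\ell$ stays within $O(\alpha)$ of $[0,\infty)$, grows logarithmically, and satisfies $\ell_y=2(1-e^{-\ell})$.

For $\gamma\in\{0,\frac12\}$, let $W_\gamma$ be the space of series $f=\sum_{m\in\mathbb Z}f_m(s)e^{im\phi}$, with $f_m$ holomorphic on $\Omega$, such that

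$$\|f\|_\gamma=\sum_m2^{|m|}\sup_\Omega|s|^\gamma|f_m(s)|<\infty .$$

Put $\|f\|'_\gamma=\|f\|_\gamma+\|f_y\|_\gamma+\|f_\phi\|_\gamma$. The space $W_0$ is a Banach algebra. By the maximum principle near $s=0$, the space $W_{1/2}$ embeds continuously in $W_0$, and it is a Banach module over $W_0$. Elements of these spaces are real-analytic for $0<s<\infty$.

At $s=0$, expand $f\in W_0$ in the monomials $s^le^{im\phi}$, $l\ge0$. The coefficients are bounded by $\alpha^{-l}\|f\|_0$. Hence $f\in\mathcal O$ exactly when only the monomials $z^j\bar z^k$ with integers $j,k\ge0$ occur. In particular, conditions such as $f+\varepsilon/z-w^\flat\in\mathcal O$ are closed. The same applies at $\infty$ in Case II.

**Lemma 4.** *Let $h\in W_{1/2}$ be symmetric, with $h\in\bar zz^{-1}\mathcal O$. In Case II assume also that $h\in s^{-2}\mathcal O_\infty$. Then $Df=h$ has a unique solution $f\in W_{1/2}$. It is symmetric, and $\|f\|'_{1/2}\le C\|h\|_{1/2}$.*

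*Proof.* The equation is $sf_m'-mf_m=h_m$. Uniqueness holds because $|s|^{m+1/2}$ is unbounded on $\Omega$. Symmetry follows from uniqueness.

By the hypotheses, the form $\omega=s^{-m-1}h_m\,ds$ is invariant under $s\mapsto-s$. It has no residue at $0$, nor at $\infty$ in Case II. In Case II its period around the annulus also vanishes, because $s\mapsto-s$ reverses the core circle. So in both cases $\omega$ has a single-valued even primitive. Define

$$f_m=s^m\int_0^s\omega\quad(m<0),\qquad f_m=-s^m\int_s^\infty\omega\quad(m\ge0).$$

In Case I, evenness shows that both ends of $\Omega$ give the same integral.

A point of $\Omega_\alpha$ is joined to $0$ by a segment, and to $\infty$ by a ray of direction $\pm1\pm i\alpha$, with the signs of its quadrant. Both paths lie in $\Omega_\alpha$. Along them $|s|$ is monotone and $|ds|\le(2/\alpha)\,\big|d|s|\big|$. For points of $\Omega_\alpha^{-1}$ use the inverted paths, which have the same properties. Integration gives

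$$|s|^{1/2}|f_m(s)|\le\frac{2}{\alpha\,|m+\frac12|}\,\sup_\Omega|s|^{1/2}|h_m| .$$

So the singularities of $f_m$ at $0$, and at $\infty$ in Case II, are removable. This estimate and $sf_m'=mf_m+h_m$ give the norm bound. ∎

**Proposition 5.** *For small $\varepsilon>0$, equation (9) has a symmetric solution $u=\varepsilon/z+f$ such that*

$$\|f\|'_{1/2}\le\varepsilon,\qquad u-w^\flat\in\mathcal O,\qquad\text{and, in Case II,}\quad u\in\mathcal O_\infty. \tag{13}$$

*Proof.* Let $\mathcal C$ be the set of symmetric $f$ satisfying (13). It is complete for $\|\cdot\|'_{1/2}$. It is nonempty, because it contains

$$\frac\varepsilon z\Big[\Upsilon\Big(0,\frac{\varepsilon\bar z}{1+s^2}\Big)-1\Big],$$

whose norm is $O(\varepsilon^2)$. Below, constants $C$ are independent of $\varepsilon$.

For $f\in\mathcal C$, estimate (12) gives $\|\xi\|_0'=\|\xi'\|'_0\le C\varepsilon$. Also $\xi$ and $\xi'$ are Lipschitz functions of $f$ in these norms. Expand $S$, $T$ and the partial derivatives of $T$ as power series in $\xi,\xi'$ in the Banach algebra $W_0$, and use
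$$T_y=T_\nu\nu_y+T_\xi\xi_y+T_{\xi'}\xi'_y .$$
Since $S-1$, $T$ and $T_\nu$ vanish at $\xi=\xi'=0$, we get for $f,\tilde f\in\mathcal C$

$$\|M-1\|_0\le C\varepsilon,\qquad\|M-\tilde M\|_0\le C\|f-\tilde f\|'_{1/2}.$$

All modes of $\xi$, and hence of $M-1$, vanish at $s=0$. For any $k\in W_0$ with this property, the Schwarz lemma gives $\|k/z\|_{1/2}\le C\|k\|_0$. Since $u_\phi=-i\varepsilon/z+f_\phi$, it follows that

$$\|\mathcal N(u)\|_{1/2}\le C\varepsilon^2,\qquad\|\mathcal N(u)-\mathcal N(\tilde u)\|_{1/2}\le C\varepsilon\,\|f-\tilde f\|'_{1/2}.$$

By Lemma 3, we may apply Lemma 4 to $h=\mathcal N(u)$. Call the solution $f^+$ and put $u^+=\varepsilon/z+f^+$. For small $\varepsilon$, the map $f\mapsto f^+$ is a contraction and $\|f^+\|'_{1/2}\le\varepsilon$.

It remains to check the other conditions in (13). The function $u^+-w^\flat$ has an expansion in monomials $s^le^{im\phi}$ with $l\ge0$, and $D$ multiplies such a monomial by $l-m$. By Lemma 3, $D(u^+-w^\flat)\in\bar z\mathcal O$. So only monomials of $\bar z\mathcal O$ and powers $z^l$ with $l\ge0$ can occur. Thus $u^+-w^\flat\in\mathcal O$. In Case II, the same argument at infinity gives $u^+\in\mathcal O_\infty$.

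Hence $f\mapsto f^+$ maps $\mathcal C$ to itself, and its fixed point solves (9). ∎

For this solution, $\hat B=1+O(\varepsilon)$ and $r_y=\sigma(1+O(\varepsilon))$ are positive. The functions $w_j$ are analytic for $0<s<\infty$. They are nonconstant, being unbounded as $s\to0$.

By Lemmas 1 and 3, $g_\varepsilon=dr^2+d\phi^2/B$ is a real-analytic metric with the real-analytic integral $Q$ of degree $n$. It is defined on the $z$-plane in Case I and on the whole sphere in Case II.

## 5. Proofs of Theorems 1 and 2

We first give a criterion that excludes other integrals. Consider a complete connected surface containing the region $0<s<\infty$ with the metric $g_\varepsilon$, and suppose that $Q$ extends to an integral of its geodesic flow.

Let $I$ be a homogeneous integral of $K$ of degree $d$. For a point $x$ of that region, let $C_x\cong\mathbb{CP}^1$ be the projective closure of the complex conic $\{K=1\}$ over $x$. Let $\Gamma_x\subset\mathbb{CP}^1\times\mathbb{CP}^1$ be the irreducible curve $(Q,I)(C_x)$.

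**Lemma 6.** *If $\Gamma_x$ is independent of $x$ on a nonempty open set $U$, then $I\in\mathbb R[K,Q]$.*

*Proof.* Shrink $U$ so that $w_1\ne0$ on it. Then neither $\Delta$ nor $E$ vanishes at a root of (3). A common root of $\Delta$ and $E$, or a double root of $E$, would be a root of (3), so there is none. Consequently $Q|_{C_x}$ has poles of order $n$ at both points at infinity, and it has a simple zero.

The critical values of $Q|_{C_x}$ other than $0$ and $\infty$ are square roots of the numbers (4). The $w_j$ are analytic and nonconstant. So no number in $\mathbb C^*$ is a critical value for every $x\in U$.

Let $\tilde\Gamma$ be the normalisation of the common curve, and let $\pi:\tilde\Gamma\to\mathbb{CP}^1$ be its first projection. For each $x\in U$, the map $Q|_{C_x}$ is a surjection $C_x\to\tilde\Gamma$ followed by $\pi$. A critical value of $\pi$ is thus a critical value of every $Q|_{C_x}$.

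It follows that $\pi$ is unbranched over $\mathbb C^*$, and therefore totally ramified over $0$. Since $Q|_{C_x}$ has a simple zero, $\deg\pi=1$.

So $I=\Psi(Q)$ on $C_x$, for a rational function $\Psi$ independent of $x\in U$. Since $I$ is finite wherever $Q$ is finite, $\Psi(q)=\sum c_jq^j$ is a polynomial. Its coefficients are real. Comparing pole orders and parity under $p\mapsto-p$, we see that $d-nj$ is even and nonnegative whenever $c_j\neq0$. The integral
$$I-\sum_j c_jQ^jK^{(d-nj)/2}$$
therefore vanishes over $U$.

At any point of the surface, a nonempty open set of covectors gives geodesics that meet $U$. This integral is polynomial on each fibre, so it vanishes everywhere. ∎

### Proof of Theorem 1

We use Case I.

**Step 1: gluing.** Put $\eta=1/\ell$, so that $\eta\to0$ as $s\to\infty$. Then

$$B_0=1+\frac{\eta^4}{(1+\eta)^3},\qquad \frac{dr_0}{d\eta}=-\frac1{2B_0\,(1+\eta)^{3/2}\,(1-e^{-1/\eta})}.$$

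Both expressions are smooth and nonzero up to $\eta=0$. So $r_0$ has a finite limit $r_*$, and $\rho=B_0^{-1/2}$ is a smooth function of $r_0\in[0,r_*]$.

By (12) and (13), $\xi=O(|s|^{-1/4})$ for large $s$ in a complex sector and $\phi$ in a complex strip. By (8) and Cauchy's estimates, the functions

$$B-B_0,\qquad b,\qquad e+\kappa/n,\qquad r-r_0 \tag{14}$$

and all their derivatives in $(y,\phi)$ are $O(s^{-1/4})=O(e^{-1/(8\eta)})$. Since
$$\partial_\eta=-\frac{1}{2\eta^2(1-e^{-1/\eta})}\,\partial_y,$$
the functions (14) vanish to infinite order along the circle $r_0=r_*$.

Extend $\rho$ smoothly beyond $r_*$ to the profile of a sphere of revolution. Choose the extension so that $\rho'$ equals an irrational constant $-\vartheta$ on some interval. Let $\mathcal A$ be the corresponding annulus, and extend the functions (14) by zero.

We obtain a smooth metric on $S^2$ with a smooth integral $Q$. On $\{r_0\ge r_*\}$ the metric is rotationally symmetric and $Q=L^\kappa(K-\frac\kappa nL^2)$.

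**Step 2: integrals of the geodesic flow.** The homogeneous parts of an integral of $K$ are integrals, so let $I$ be homogeneous.

The annulus $\mathcal A$ is part of a flat cone of angle $2\pi|\vartheta|$. Local integrals of the Euclidean plane are polynomials in the two linear momenta and the angular momentum [T], and these three are algebraically independent. On the universal cover of $\mathcal A$, the integral $I$ is therefore one such polynomial. It is invariant under the rotation by $2\pi\vartheta$ about the vertex, hence under all rotations. Thus $I$ is a polynomial in $K$ and $L$ over $\mathcal A$.

On $\{K=1\}$ over $\mathcal A$ we therefore have
$$(Q,I)=(R(L),R_1(L)),\qquad R(l)=l^\kappa\Big(1-\frac\kappa nl^2\Big),$$
for some polynomial $R_1$.

The curves $\phi=\mathrm{const}$ are geodesics, and they cross $\mathcal A$. So for any $x$ with $0<s<\infty$, all unit covectors at $x$ close to $dr$ give geodesics that enter $\mathcal A$. Hence $\Gamma_x$ shares an arc with the irreducible curve parametrised by $(R,R_1)$, and the two curves coincide. By Lemma 6, $I\in\mathbb R[K,Q]$.

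**Step 3: the potential.** Let $V=V(r_0)$ be any nonzero smooth function on the sphere supported in $\{r_0>r_*\}$. Put

$$H=K+V,\qquad \tilde Q=Q+VL^\kappa .$$

Off the support of $V$, these are $K$ and $Q$. On $\{r_0>r_*\}$ we have $\tilde Q=L^\kappa(H-\frac\kappa nL^2)$ and $\{H,L\}=0$. So $\{H,\tilde Q\}=0$ everywhere.

The leading homogeneous part of any integral of $H$ is an integral of $K$. By Step 2 it is a polynomial in $K$ and $Q$. Subtracting the same polynomial in $H$ and $\tilde Q$ lowers the degree. By induction, every integral lies in $\mathbb R[H,\tilde Q]$. Finally, $Q$ is independent of $K$, since it is nonconstant on the conics $C_x$.

For $\mathbb{RP}^2$ or $\mathbb R^2$, finish the symmetric part with a flat Möbius band or with a complete rotationally symmetric end. The function $L$ is well defined there, and the proof is unchanged. ∎

### Proof of Theorem 2

We use Case II. As $\varepsilon\to0$, we have $\xi\to0$ in $W_0$. So $g_\varepsilon$ and $Q$ converge, with all derivatives, to their background values away from the poles. Near $z=0$, the functions $r/s$ and $s^2B$ converge uniformly on a fixed complex bidisc in $(z,\bar z)$, where division by $z\bar z$ is continuous on its multiples. The same holds at $z=\infty$. The formula for $K$ in Lemma 3 then gives $g_\varepsilon\to g_0$ in $C^\infty$.

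Let $l_1$ be the least critical value of $\rho$. For $0<l<l_1$, the set $\{\rho\ge l\}$ is an interval, and $\{K=1,\ L=l\}$ is a Liouville torus of $g_0$. Its rotation angle is

$$\Theta(l)=2\int_{\rho>l}\frac{l\,dr_0}{\rho\sqrt{\rho^2-l^2}},$$

which tends to $2\pi$ as $l\to0$.

Suppose that $\Theta$ is constant. By Fatou's lemma, $\int_{\rho>l_1}(\rho^2-l_1^2)^{-1/2}dr_0$ is finite. Since $\rho$ is analytic, a critical point at level $l_1$ must then be a strict local maximum. The interval $\{\rho\ge l_1\}$ is therefore a single point. So $l_1=\max\rho$ and $\Theta\equiv2\pi$, and all geodesics are closed, contrary to the hypothesis.

We can therefore choose $0<l'<l''<l_1$ with $\Theta(l')\ne\Theta(l'')$. Since $R'>0$ on $(0,1)$, the tori with $l\in[l',l'']$ are regular components of the level sets $\{K=1,\ Q=R(l)\}$. They persist as such for small $\varepsilon$, and their rotation numbers depend continuously on $(\varepsilon,l)$.

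Fix a small $\varepsilon>0$. Infinitely many of these tori have irrational rotation number. By Liouville's theorem they carry dense orbits, so any homogeneous integral $I$ is constant on each of them.

Take a nonempty open set $U$, relatively compact in $\{\rho>l''\}$. For $\varepsilon=0$, each unit cotangent circle over $\overline U$ meets all the tori transversally, and this persists for small $\varepsilon$. So the irreducible curves $\Gamma_x$, $x\in U$, have infinitely many common points, and they coincide. By Lemma 6, $I\in\mathbb R[K,Q]$. ∎

## 6. Proof of Theorem 3

**Commutation.** Put $N=\nabla\Phi$. For a constant vector $a$, we have $a\cdot v=p\cdot(a\times N)$, the momentum of a vector field tangent to $\Sigma$. For constant vectors $a,b$,

$$\{a\cdot x,\ b\cdot v\}=\det(a,b,N),$$
$$\{a\cdot v,\ b\cdot v\}=\Phi''(p\times a,\,b\times N)-\Phi''(p\times b,\,a\times N)=\det(a,b,\Phi''v).$$

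To see the last equality, start from
$$(a\times b)\otimes N+(b\times N)\otimes a+(N\times a)\otimes b=\det(a,b,N)\,\mathrm{Id}.$$
Taking the cross product of each second factor with $p$ gives a skew tensor, and its contraction with the symmetric form $\Phi''$ is zero.

Thus, for any functions $\mathcal F,\mathcal G$ of $(x,v)$,

$$\{\mathcal F,\mathcal G\}=\det(\mathcal F_x,\mathcal G_v,N)+\det(\mathcal F_v,\mathcal G_x,N)+\det(\mathcal F_v,\mathcal G_v,\Phi''v).$$

Let $\lambda$ be affine, and take
$$\mathcal F=\tfrac12\Phi''_x(v,v)+\lambda(x),\qquad \mathcal G=\Phi_3(v)+\lambda'(v).$$
Then $\mathcal F_x=\mathcal G_v$, $\mathcal G_x=0$ and $\mathcal F_v=\Phi''v$. All three determinants vanish.

Now apply coupling-constant metamorphosis [HGDR]. For a constant $h$, take $\lambda=\lambda_1-h\lambda_0$. Then $\mathcal F=\lambda_0(H-h)$ and $\mathcal G=Q+(H-h)\lambda_0'(v)$. On the level $H=h$ we get $0=\{\mathcal F,\mathcal G\}=\lambda_0\{H,Q\}$. Since $h$ is arbitrary, $\{H,Q\}=0$.

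**(a)** Use coordinates $x_3=\zeta$ and $x_1+ix_2=\sqrt{F(\zeta)}\,e^{i\phi}$. Then $v=2p_\phi\partial_\zeta-2p_\zeta\partial_\phi$, and

$$\tfrac12\Phi''(v,v)=v_1^2+v_2^2-\tfrac12F''v_3^2=4\Big(Fp_\zeta^2+\frac{F'^2-2FF''}{4F}\,p_\phi^2\Big). \tag{15}$$

The choices $\lambda_0=8$ or $8x_3$, and $\lambda_1=8(c_1x_1+c_2x_3+c_3)$, give (1).

**(b)** Suppose that $\Phi''_x(v,v)=0$ for a nonzero tangent vector $v$ at a point $x$ of a compact component. Then $\Phi(x+tv)=t^3\Phi_3(v)$.

If $\Phi_3(v)=0$, the component contains a whole line, which is impossible. Otherwise the line meets the closed surface only at $x$, and crosses it there because $\Phi$ changes sign. This is also impossible.

So $\Phi''$ is definite on the tangent planes. The component has positive Gaussian curvature in $\mathbb R^3$ and is a sphere, and the quadratic part of $H$ is definite.

**(c)** Take $\lambda_0=4$ and $\Phi=|x|^2-1+\varepsilon C(x)$, with $C$ a cubic form. For $\varepsilon=0$ we get the unit round metric. The first variation of the curvature is a linear, $SO(3)$-equivariant function of $C$.

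For $C=x_3^3$, formula (15) gives the metric $d\zeta^2/F+4F\,d\phi^2/G$, where
$$F=1-\zeta^2-\varepsilon\zeta^3,\qquad G=F'^2-2FF''=4+4\varepsilon(3\zeta-\zeta^3)+O(\varepsilon^2).$$
Its curvature is
$$1+\tfrac{15}2\,\varepsilon\,\big(\zeta^3-\tfrac35\zeta\big)+O(\varepsilon^2).$$
The first-order term is a nonzero spherical harmonic of degree 3. By Schur's lemma, the first variation is nonzero for every nonzero harmonic cubic $C$.

Now take $C=x_1x_2x_3$ and a small $\varepsilon\ne0$. The metric has nonconstant curvature and is invariant under the tetrahedral rotation group $A_4$. We use two known facts.

* For a metric of nonconstant curvature on $S^2$, the space of homogeneous quadratic integrals has dimension at most 2 [K1, Ko].
* The trace-free part of a quadratic integral is the real part of a holomorphic section of $(T^{1,0}S^2)^{\otimes2}$ [Ko].

The group $A_4$ has no nontrivial one-dimensional real representation. So, by the first fact, the section attached to any quadratic integral is $A_4$-invariant. It must vanish at the eight points fixed by rotations of order 3. The bundle has degree 4, so the section is zero. The integral is then a function times $K$, and hence a constant multiple of $K$.

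Quadratic integrals form the kernel of a differential operator with injective symbol on a compact manifold. The dimension of this kernel is upper semicontinuous, so the same conclusion holds for all nearby pairs $(\Phi,\lambda_0)$.

For such pairs there is no Killing vector field, since its square would be a quadratic integral not proportional to $K$. Taking leading parts shows that every integral of $H$ of degree at most 2 is an affine function of $H$. Finally, $Q$ has nonzero cubic part and is odd in $p$, so it is independent of $H$. ∎

*Remark.* The level set $\{H=h,\ Q=q\}$ consists of the lines $t\mapsto(x+tv,\,t)$ on the cubic threefold $\Phi+w^2(\lambda_1-h\lambda_0)=qw^3$. Theorem 3 is thus an analogue of Voisin's observation [Vo] that the lines on a hyperplane section of a cubic fourfold form a Lagrangian surface.
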